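\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks
\begin{document}

\title{Classification of solutions to the Gelfand problem on annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}
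\maketitle

\begin{abstract}
\noindent
We find all the solutions of the \emph{Gelfand problem}
$$\begin{cases}-\Delta u=\rho^2|x|^{2\alpha}e^u&\text{in }\Omega\\u=0&\text{on }\pa\Omega\end{cases}$$
on every planar annulus $\Omega$, for all $\alpha\in\R$ and $\rho>0$. Besides the radial ones, there is exactly one rotation orbit of solutions for each integer $k\ge1$ below an explicit threshold, and it is given by elliptic functions. Hence blowing-up solutions with $N$ peaks are unique up to rotations, and the mean field equation has a unique solution for all masses outside a sequence of exponentially shrinking intervals.\\
The proof attaches to each solution a Hill operator with complex potential and shows that its spectrum is real, with at most one gap.
\end{abstract}

\section{Introduction}

This paper deals with the \emph{Gelfand problem}
\begin{equation}\label{liou}
\begin{cases}-\Delta u=\rho^2V(x)e^u&\text{in }\Omega\\u=0&\text{on }\pa\Omega,\end{cases}
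\end{equation}
on a smooth bounded domain $\Omega\subset\R^2$, with $\rho>0$ and $0<V\in C^\infty(\ol\Omega)$. The equation describes conformal metrics of prescribed curvature and the mean field limit of point vortices \cite{clmp}. Solutions are classical, hence smooth up to the boundary. The \emph{mass} of a solution is $m(u):=\rho^2\int_\Omega Ve^u$.

When $\rho\to0$ and the mass stays bounded, solutions are governed by the reduced functional
$$\mc F(x^1,\dots,x^N):=\sum_iH_\Omega(x^i,x^i)+\sum_{i\ne j}G_\Omega(x^i,x^j)+\frac1{4\pi}\sum_i\log V(x^i),$$
built from the Green function $G_\Omega$ and its regular part $H_\Omega$.

\begin{theorem}[\cite{ns1,mw}]\label{known}
Let $u_n$ solve \eqref{liou} with $\rho_n\to0$ and bounded masses. Along a subsequence, there are $N\ge0$ distinct points $x^i\in\Omega$ such that $m(u_n)\to8\pi N$ and $\rho_n^2Ve^{u_n}\rightharpoonup8\pi\sum_i\delta_{x^i}$. If $N\ge1$, they form a critical point of $\mc F$.
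\end{theorem}

Stable critical points of $\mc F$ do generate such solutions \cite{bp,dkm,egp}, and a non-degenerate one generates only one family \cite{bjly}. Battaglia, Grossi and Pistoia \cite{bgp} showed that a degenerate one can generate several. All these results are local. The question behind them is global: how many solutions does \eqref{liou} have, and what are they? On certain simply connected domains the solutions of mass below $8\pi$ form a single curve \cite{suz,bj}. A hole changes the picture, since the number of solutions then grows without bound as $\rho\to0$ \cite{dkm} and the mass can diverge \cite{kpv}.

The basic example is
\begin{equation}\label{ann}
\Omega=\{a<|x|<b\},\quad0<a<b,\qquad V(x)=|x|^{2\alpha},\quad\alpha\in\R.
\end{equation}
Here every critical point of $\mc F$ is degenerate, because of rotations. For $V\equiv1$, the radial solutions and the symmetry-breaking bifurcations from them were described by Lin \cite{lin} and by Nagasaki and Suzuki \cite{ns2}. Dancer \cite{dan} continued the bifurcating branches globally, and Kan \cite{kan} found explicit solutions of the limit problem for a vanishing hole. To our knowledge, it has remained open whether the branches turn or bifurcate again, whether there are other components, and whether the number of rotation orbits of solutions is finite. We answer these questions by determining the whole solution set.

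\begin{definition}
A non-radial solution on an annulus has \emph{order} $k$ if it is invariant under exactly $k$ rotations, the identity included.
\end{definition}

Every non-radial solution has some order $k\ge1$, so no symmetry is assumed in what follows.

\begin{theorem}\label{main}
Assume \eqref{ann}. There are numbers $\rho^*>\rho_1>\rho_2>\dots>0$ and a constant $C=C(a,b,\alpha)$, with $C^{-1}\le\rho_kk^{-1}(b/a)^{k/2}\le C$, such that:
\begin{itemize}
\item[(i)] Problem \eqref{liou} has exactly two radial solutions if $\rho<\rho^*$, one if $\rho=\rho^*$, and none if $\rho>\rho^*$.
\item[(ii)] It has a solution of order $k$ if and only if $\rho<\rho_k$. This solution $u_{k,\rho}$ is unique up to rotations.
\item[(iii)] One can choose $u_{k,\rho}$ continuous in $\rho$. As $\rho\nearrow\rho_k$, it converges uniformly to the radial solution with larger mass.
\item[(iv)] $8\pi k<m(u_{k,\rho})<8\pi k+C\rho$ for all $k\ge1$ and $\rho<\rho_k$.
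\end{itemize}
In particular, for $\rho_{K+1}\le\rho<\rho_K$ the solution set consists of two points and $K$ circles.
\end{theorem}

\begin{remark}
The $\rho_k$ solve elementary equations (see \eqref{phi} and \eqref{kstar}), and $u_{k,\rho}$ is given by formula \eqref{explicit}. Item (i) is classical, and the $\rho_k$ are the bifurcation values known from \cite{lin,ns2} when $V\equiv1$. The estimate (iv) is uniform in $k$, so it also covers solutions with diverging mass.
\end{remark}

The first consequence is that, in contrast with \cite{bgp}, degeneracy produces no multiplicity here beyond rotations.

\begin{corollary}\label{blow}
Assume \eqref{ann} and let $N\ge1$. If $u_n$ blows up at $N$ points as in Theorem \ref{known}, then $u_n$ is a rotation of $u_{N,\rho_n}$ for large $n$, and the points are equally spaced on a circle centered at $0$.
\end{corollary}

The second consequence concerns the mean field equation
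\begin{equation}\label{mf}
-\Delta u=m\frac{Ve^u}{\int_\Omega Ve^u}\ \text{ in }\Omega,\qquad u=0\ \text{ on }\pa\Omega,
\end{equation}
for which uniqueness on multiply connected domains is known when $m\le8\pi$ \cite{bl}.

\begin{corollary}\label{meanfield}
Assume \eqref{ann}. For every $m>0$, problem \eqref{mf} has exactly one radial solution. There are numbers $0<\varepsilon_k\le Ck(a/b)^{k/2}$ such that a solution of order $k$ exists if $0<m-8\pi k<\varepsilon_k$, and only if $0<m-8\pi k\le\varepsilon_k$. Hence the solution is unique for every $m$ outside $\bigcup_{k\ge1}(8\pi k,8\pi k+\varepsilon_k]$.
\end{corollary}

The proof is not perturbative. Following Liouville, we attach to a solution a holomorphic function $q$ and the operator $H=-\pa_z^2+q$. On a torus with singular sources, $q$ is elliptic from the outset, which is the basis of the counts in \cite{clw,cz}. For the Dirichlet problem it is an unknown function on a strip. We use two new facts to identify it. First, $H$ is symmetric in a Bergman space whose weight comes from the solution itself, so its spectrum is real. Second, the two boundary conditions produce a harmonic function of the spectral parameter whose level sets allow only one gap. Then $q$ is a Lam\'e potential, and the remaining period conditions turn out to be monotone.

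Several tools are borrowed. The boundary conditions act as Darboux transformations, as in the dressing chains of \cite{vs}. The harmonic function is modelled on the quasi-momentum of \cite{mo}. The step from one gap to Lam\'e's equation is Hochstadt's argument \cite{hoc}. The closest rigidity theorems we know are those for the Benjamin--Ono and intermediate long-wave equations \cite{at,alt}, which we do not use.

In Section 2 we move the problem to a strip, and in Section 3 we study the spectrum of $H$. Section 4 gives the explicit form of the solutions. In Section 5 we solve the period conditions, and in Section 6 we estimate the mass and prove the corollaries. The Appendix contains the computations on radial solutions.

\section{Reduction to a strip}

Set $L=\log(b/a)$, $z=\theta+iy$, $S=\{0<y<L\}$, $\Gamma_0=\{y=0\}$ and $\Gamma_1=\{y=L\}$. The substitution
\begin{equation}\label{subst}
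x=be^{iz},\qquad w(z)=\sqrt2\,\rho^{-1}|x|^{-1-\alpha}e^{-u(x)/2}
\end{equation}
turns the equation into $\Delta\log w=w^{-2}$. Thus we look for positive $2\pi$-periodic solutions $w\in C^\infty(\ol S)$ of
\begin{equation}\label{strip}
w\Delta w-|\nabla w|^2=1\ \text{ in }S,\qquad w=w_j\ \text{ on }\Gamma_j,\quad j=0,1.
\end{equation}
Here $w_j=c_j/\rho$, with $c_j>0$ depending only on $a,b,\alpha$. After replacing $y$ by $L-y$ if necessary, we assume $w_0\ge w_1$, so that
$$E_j:=-\frac1{4w_j^2}\quad\text{satisfy}\quad E_1\le E_0<0.$$

We will solve \eqref{strip} for all $L,w_0,w_1$ and all periods. For $\kappa\ge1/w_1$ let
\begin{equation}\label{phi}
\varphi(\kappa):=\arcosh(\kappa w_0)+\arcosh(\kappa w_1)-\kappa L,\qquad g_j(\kappa):=\sqrt{\kappa^2-w_j^{-2}}.
\end{equation}
Then $\varphi'=1/g_0+1/g_1-L$, so $\varphi$ is strictly concave and tends to $-\infty$. It has a zero with $\varphi'<0$ exactly when $\max\varphi>0$, and this zero $\kappa_*$ is unique. The function $k^{-1}\artanh(k/g)$ increases from $1/g$ to $+\infty$ on $(0,g)$. Hence the equation
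\begin{equation}\label{kstar}
\artanh\frac k{g_0(\kappa)}+\artanh\frac k{g_1(\kappa)}=kL,\qquad0<k<g_1(\kappa),
\end{equation}
has a solution exactly when $\varphi'(\kappa)<0$, and then only one. We call $k_*$ the solution for $\kappa=\kappa_*$.

\begin{theorem}\label{periodic}
If $\max\varphi\le0$, every periodic solution of \eqref{strip} is independent of $\theta$. If $\max\varphi>0$, there is a solution with minimal period $\omega>0$ if and only if $\omega>2\pi/k_*$, and it is unique up to translations in $\theta$.
\end{theorem}

The starting point is the following lemma.

\begin{lemma}\label{basic}
Let $w$ be a periodic solution of \eqref{strip}. Set $q:=w_{zz}/w$, and $\gamma_j:=w_y/(2w)$ on $\Gamma_j$.
\begin{itemize}
\item[(a)] The function $q$ is holomorphic in $S$, and
\begin{equation}\label{miura}
q=E_j-\gamma_j^2-i\gamma_j'\quad\text{on }\Gamma_j.
\end{equation}
\item[(b)] The solution $w$ is determined by $q$ and by the values of $w,\nabla w$ at one point, and it depends continuously on these data.
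\item[(c)] If $q$ is constant, then $w$ is independent of $\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
The equation reads $ww_{z\bar z}-w_zw_{\bar z}=\frac14$. Applying $\pa_z$ gives $q_{\bar z}=0$. On $\Gamma_j$ we have $w_{\theta\theta}=0$, $w_{yy}/w=w_j^{-2}+4\gamma_j^2$ and $w_{\theta y}/w=2\gamma_j'$, which gives \eqref{miura}.

The vector $(w,w_z,w_{\bar z},w_{z\bar z})$ has $z$-derivative $(w_z,qw,w_{z\bar z},qw_{\bar z})$, and a similar $\bar z$-derivative. So it solves a linear ODE along every path. Its last entry is determined by the others through the equation, and (b) follows.

If $q$ is constant, so is $\gamma_0'$, and then so is $\gamma_0$ by periodicity. By (b), $w$ coincides with its translates.
\end{proof}

Parts (a) and (b) do not use periodicity, and \eqref{miura} holds on any horizontal line where $w$ is constant.

\section{Linear theory}

In this section $w$ is a solution of \eqref{strip} with period $\Pi$, and $H:=-\pa_z^2+q$. For $E\in\C$ let $\mc S_E$ be the two-dimensional space of solutions of $H\psi=E\psi$, holomorphic in $S$ and smooth in $\ol S$. The translation $M\psi(z):=\psi(z+\Pi)$ acts on $\mc S_E$ with determinant $1$, and its trace $\Theta(E)$ is entire. We say that $\psi$ has \emph{multiplier} $\mu$ if $M\psi=\mu\psi$. The \emph{spectrum}
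$$\Sigma:=\{E\in\C:\ \Theta(E)\in[-2,2]\}$$
is the set where the eigenvalues of $M$ have modulus $1$. Our goal is the following.

\begin{proposition}\label{onegap}
Either $\Sigma=[e_1,+\infty)$, or $\Sigma=[e_1,e_2]\cup[e_3,+\infty)$ with $e_1<e_2<e_3$. The $e_l$ are simple zeros of $\Theta^2-4$. All its other zeros are double, and $M=\pm\mathrm{Id}$ at each of them.
\end{proposition}

Let $R(z,E)$ be the value at $z+\Pi$ of the solution with $\psi(z)=0$ and $\psi'(z)=1$. We will use the standard asymptotics, valid for complex potentials \cite[Chapter 1]{pt}:
\begin{equation}\label{asym}
|\Theta(E)-2\cos(\Pi\sqrt E)|+|\sqrt E\,R(z,E)-\sin(\Pi\sqrt E)|\le C|E|^{-1/2}e^{\Pi|\Im\sqrt E|}\quad\text{for }|E|\ge1.
\end{equation}

\subsection{The boundary conditions}

On $\Gamma_j$ let $D_j:=\pa_\theta+i\gamma_j$ and $\ol D_j:=\pa_\theta-i\gamma_j$. For $\psi\in\mc S_E$ define, on $\Gamma_j$,
$$A_j[\psi]:=|D_j\psi|^2+(E-E_j)|\psi|^2.$$
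We write $W(\psi,\chi):=\psi\chi'-\psi'\chi$.

\begin{lemma}\label{conj}
For $\psi\in\mc S_E$ there is a unique $C_j\psi\in\mc S_{\bar E}$ equal to $\ol{D_j\psi}$ on $\Gamma_j$. The map $C_j$ is antilinear, commutes with $M$, and satisfies $C_j^2=E_j-E$ on $\mc S_E$. On $\Gamma_j$,
\begin{equation}\label{wa}
W(\psi,C_j\psi)=-\ol{A_j[\psi]},\qquad\pa_\theta A_j[\psi]=2i(\Im E)\,\bar\psi D_j\psi.
\end{equation}
Moreover, $\Theta$ is real on $\R$ and $[E_1,+\infty)\subset\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{miura}, $H=E_j-\ol D_jD_j$ on $\Gamma_j$. So $\chi:=\ol{D_j\psi}$ satisfies $D_j\chi=(E_j-\bar E)\bar\psi$, and therefore $H\chi=\bar E\chi$ on $\Gamma_j$. It extends to the element of $\mc S_{\bar E}$ with the same Cauchy data at one point, and $C_j^2=E_j-E$. The identities \eqref{wa} follow from $W(\psi,\chi)=\psi D_j\chi-\chi D_j\psi$ and $\pa_\theta|f|^2=2\Re(\bar fD_jf)$.

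For real $E\ne E_1$, the antilinear bijection $C_1$ of $\mc S_E$ commutes with $M$, so $\Theta(E)$ is real. Let $E>E_1$ and let $\psi\ne0$ have multiplier $\mu$. Then $C_1\psi$ has multiplier $\bar\mu$. It is independent of $\psi$, because $C_1\psi=c\psi$ would give $|c|^2=E_1-E<0$. Hence $|\mu|^2=\det M=1$.
\end{proof}

\subsection{Reality of the spectrum}

Define
$$(\phi,\chi):=\int_0^L\!\!\int_0^\Pi w\,\phi\bar\chi\,d\theta\,dy,\qquad B_j(\phi,\chi):=\int_0^\Pi\big(i\bar\chi D_j\phi\big)\big|_{\Gamma_j}\,d\theta.$$

\begin{lemma}\label{berg}
Let $\phi,\chi$ be holomorphic in $S$ and smooth in $\ol S$, with the same multiplier of modulus $1$. Then
\begin{equation}\label{green}
2(H\phi,\chi)=w_1B_1(\phi,\chi)-w_0B_0(\phi,\chi).
\end{equation}
In particular $(H\phi,\chi)=(\phi,H\chi)$.
\end{lemma}

\begin{proof}
Since $qw=w_{zz}$ and $\pa_z\bar\chi=0$,
$$w\bar\chi H\phi=-\pa_z\big((w\phi'-w_z\phi)\bar\chi\big).$$
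The expression in brackets is periodic, and $w\phi'-w_z\phi=w_jD_j\phi$ on $\Gamma_j$. Integration gives \eqref{green}. The forms $B_j$ are Hermitian on these functions because $\gamma_j$ is real.
\end{proof}

\begin{lemma}\label{bands}
The set $\Sigma$ is real. It is the disjoint union of a half-line containing $[E_1,+\infty)$ and of finitely many compact intervals of positive length, called \emph{bounded bands}. The zeros of $\Theta^2-4$ are simple at the endpoints of these intervals and double elsewhere. At the double zeros, $M=\pm\mathrm{Id}$.
\end{lemma}

\begin{proof}
Lemma \ref{berg} applied to an eigenfunction gives $\Sigma\subset\R$. If $\Theta\mp2$ vanishes to order $n$ at a point, then near that point $\Sigma$ consists of $n$ arcs issuing from it. So $n=1$ at endpoints and $n=2$ at interior points. By \eqref{asym}, $\Sigma$ is bounded below. Its endpoints form a discrete subset of $(-\infty,E_1]$, so there are finitely many.

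Suppose that $M\ne\pm\mathrm{Id}$ at a double zero $E_*$ of $\Theta\mp2$. Represent $M$ by a matrix acting on Cauchy data at a fixed point. Take a column of the adjugate of $M\mp\mathrm{Id}$ which is nonzero at $E_*$, and let $\psi_E\in\mc S_E$ have these data. Since $\det(M\mp\mathrm{Id})=2\mp\Theta$, we get $(M\mp\mathrm{Id})\psi_E=O((E-E_*)^2)$. So at $E=E_*$ both $\psi:=\psi_E$ and $\dot\psi:=\pa_E\psi_E$ have multiplier $\pm1$, and $(H-E_*)\dot\psi=\psi$. Lemma \ref{berg} gives $(\psi,\psi)=(\dot\psi,(H-E_*)\psi)=0$, a contradiction.
\end{proof}

\subsection{The number of gaps}

For $E\notin\Sigma$ let $\mu(E)$ be the eigenvalue of $M$ with $|\mu|<1$. We denote the upper half-plane by $\C_+$.

\begin{lemma}\label{harm}
There is a function $\Lambda$, holomorphic in $\C_+$ and continuous in $\ol{\C_+}\setminus\{E_0,E_1\}$, with the following properties, where $h:=\Im\Lambda$.
\begin{itemize}
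\item[(a)] $\left|h-\frac{2L}\Pi\log\frac1{|\mu|}\right|\le\pi$ in $\C_+$.
\item[(b)] $\Re\Lambda=0$ on $\R\setminus\Sigma$.
\item[(c)] $h\in\{0,\pi\}$ on $\Sigma\cap(-\infty,E_1)$, $h=\frac\pi2$ on $(E_1,E_0)$, and $h=0$ on $(E_0,+\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: definition.} Let $E\notin\Sigma$ and let $0\ne\psi\in\mc S_E$ have multiplier $\mu(E)$. Both $C_0\psi$ and $C_1\psi$ are nonzero elements of $\mc S_{\bar E}$ with multiplier $\bar\mu$. So $C_1\psi=\bar\tau\,C_0\psi$ for some $\tau(E)\ne0$, that is,
$$C_0C_1\psi=\tau(E)(E_0-E)\psi.$$
The linear map $C_0C_1$ of $\mc S_E$ is entire in $E$ and invertible for $E\ne E_0,E_1$. Hence $\tau$ is holomorphic off $\Sigma$. The cluster set of $\tau(E)(E_0-E)$ from $\C_+$ at a real point is connected and consists of eigenvalues of $C_0C_1$, so it is one point. Thus $\tau$ extends continuously, without zeros, to $\ol{\C_+}\setminus\{E_0,E_1\}$. With the principal square root, define $\Lambda$ by
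$$e^{-\Lambda}=\tau\sqrt{\frac{E-E_0}{E-E_1}};$$
its branch is fixed in Step 2. If $E\in\R\setminus\Sigma$, then $\mu$ is real, so $C_j\psi=d_j\psi$ with $|d_j|^2=E_j-E$. Then $|\tau|=|d_1/d_0|$, which gives (b).

\emph{Step 2: a formula for $h$.} Let $E\in\C_+$ and $A_j=A_j[\psi]$. Then $A_j\ne0$ and $0\le\arg A_j\le\arg(E-E_j)<\pi$, and $\arg A_j$ is periodic. Set $\nu:=\frac2\Pi\log|\mu|$. The function
$$Y(z):=-e^{-\nu z}\,W(\psi,C_0\psi)(z)$$
is holomorphic and $\Pi$-periodic. By \eqref{wa}, it has no boundary zeros and
$$\arg Y=-\arg A_0\ \text{ on }\Gamma_0,\qquad\arg Y=\arg\tau-\nu L-\arg A_1\ \text{ on }\Gamma_1.$$
Its winding number along both lines is zero. By the argument principle, $Y$ has no zeros in $S$ and has a periodic holomorphic logarithm. The mean $\langle\,\cdot\,\rangle$ of this logarithm over a period is the same on the two lines. Therefore
$$\arg\tau=\nu L+\langle\arg A_1\rangle-\langle\arg A_0\rangle\pmod{2\pi}.$$
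The right-hand side is continuous in $E$, so we can choose the branch of $\Lambda$ for which
\begin{equation}\label{hform}
h=-\nu L+\beta_0-\beta_1,\qquad\beta_j:=\langle\arg A_j\rangle-\tfrac12\arg(E-E_j)\in\left[-\tfrac\pi2,\tfrac\pi2\right].
\end{equation}
This proves (a).

\emph{Step 3: values on $\Sigma$.} By continuity it suffices to consider $E_*\in\Sigma\setminus\{E_0,E_1\}$ with $|\Theta(E_*)|<2$. Near $E_*$ the two eigenvalues and eigenfunctions of $M$ are holomorphic in $E$. Let $\psi^+$ be the limit of $\psi$ from $\C_+$. Then $\psi^-:=C_0\psi^+$ has the other multiplier. By \eqref{wa}, the $A_j[\psi^\pm]$ are real constants. They are nonzero, being Wronskians of solutions with different multipliers, and they are positive if $E_*>E_j$. So \eqref{hform} gives
\begin{equation}\label{hval}
h(E_*)=\tfrac\pi2\Big(\mathbf1_{\{E_*<E_1\}}\sgn A_1[\psi^+]-\mathbf1_{\{E_*<E_0\}}\sgn A_0[\psi^+]\Big).
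\end{equation}
This settles the case $E_*>E_0$. Now let $E_*<E_0$.

For any $\psi\in\mc S_E$ with multiplier $\mu$, integrating the second identity in \eqref{wa} gives
$$(|\mu|^2-1)A_j[\psi]\big|_{\theta=0}=2(\Im E)B_j(\psi,\psi).$$
Apply this to both eigenfunctions at $E=E_*+i\varepsilon$ and let $\varepsilon\searrow0$. We obtain
$$B_j(\psi^\pm,\psi^\pm)=\mp\varkappa A_j[\psi^\pm],\qquad\varkappa:=\lim_{\varepsilon\searrow0}\frac{1-|\mu(E_*+i\varepsilon)|^2}{2\varepsilon}\ge0.$$
By \eqref{green},
$$2E_*(\psi^\pm,\psi^\pm)=\pm\varkappa\big(w_0A_0[\psi^\pm]-w_1A_1[\psi^\pm]\big).$$
The left-hand side is negative, so
$$w_1A_1[\psi^+]>w_0A_0[\psi^+],\qquad w_0A_0[\psi^-]>w_1A_1[\psi^-].$$
If $E_*<E_1$, the first inequality and \eqref{hval} give $h(E_*)\in\{0,\pi\}$. If $E_1<E_*<E_0$, the second gives $A_0[\psi^-]>0$. Since $A_0[C_0\psi^+]=(E_*-E_0)A_0[\psi^+]$, we get $A_0[\psi^+]<0$ and $h(E_*)=\frac\pi2$.
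\end{proof}

\begin{proof}[Proof of Proposition \ref{onegap}]
By Lemma \ref{bands}, we only have to show that there is at most one bounded band. We use the extended minimum principle \cite[Theorem 3.6.9]{ran}: on a subdomain of $\C\setminus\Sigma$, a harmonic function which is bounded below, and has nonnegative lower limits at all but finitely many boundary points ($\infty$ included), is nonnegative.

Extend $h$ by $h(\bar E)=h(E)$. By Lemma \ref{harm} and Schwarz reflection, $h$ is harmonic in $\C\setminus\Sigma$, continuous off $\{E_0,E_1\}$, locally bounded, and bounded below. Hence $h\ge0$. It is not constant, since $h\to+\infty$ as $E\to-\infty$ by (a) and \eqref{asym}.

On a bounded band, $h$ is constant, so $\Lambda$ continues analytically across its interior. The function $\Re\Lambda$ vanishes at both endpoints and is not constant on the band. So its derivative along the band takes both signs. This derivative equals the upward normal derivative $\pa_nh$. As $h\ge0$, the value $0$ is excluded. Thus \emph{on every bounded band $h=\pi$, and $\pa_nh$ takes both signs}.

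Suppose there are two bounded bands. Choose an interior point $x_1$ of the left one with $\pa_nh(x_1)<0$, and an interior point $x_2$ of the right one with $\pa_nh(x_2)>0$. Let $U_-$ be the component of $\{h<\pi\}\setminus\Sigma$ containing the points just above $x_1$. By the minimum principle, $U_-$ has a boundary point $x_3\ne E_0,E_1$ with $h(x_3)<\pi$. This point lies in $\Sigma$, hence on the unbounded band, so $x_1<x_2<x_3$.

Take a path from $x_1$ to $x_3$ on which $h<\pi$ after the starting point. Fold it into $\ol{\C_+}$ and move it slightly, to get a simple arc from $x_1$ to $x_3$ whose interior lies in $\C_+\cap\{h<\pi\}$. Together with its mirror image, it forms a Jordan curve around $x_2$. So the component of $\{h>\pi\}\setminus\Sigma$ containing the points just above $x_2$ is bounded. On its boundary $h\le\pi$, except possibly at $E_0,E_1$. This contradicts the minimum principle for $\pi-h$.
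\end{proof}

\section{Profile of the solutions}

We now reduce \eqref{strip} to two equations in three unknowns. Given $e_1<e_2<e_3$, set
$$P(E):=\prod_{l=1}^3(E-e_l),\qquad Q(\xi):=(\xi^2+e_3-e_1)(\xi^2+e_3-e_2),$$
\begin{equation}\label{omega}
\omega:=\int_{e_2}^{e_3}\frac{dE}{\sqrt{-P(E)}}=2\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{e_2\cos^2\vartheta+e_3\sin^2\vartheta-e_1}}.
\end{equation}
The unknowns will be $(e_1,e_2,\xi_1)$, with $e_3:=E_1-\xi_1^2$ and $\xi_0:=\sqrt{E_0-e_3}$. They range over the connected open set
$$\mc D:=\{(e_1,e_2,\xi_1)\in\R^3:\ e_1<e_2<e_3,\ \xi_0+\xi_1>0\}.$$
The last condition is automatic if $E_0>E_1$, and it means $\xi_1>0$ if $E_0=E_1$. Define
$$I:=\sum_{j=0}^1\int_{\xi_j}^{\infty}\frac{d\xi}{\sqrt{Q(\xi)}},\qquad J:=K(\xi_0)+K(\xi_1),\qquad K(\xi):=\pv\int_\xi^{\infty}\frac{d\eta}{(\eta^2+e_3)\sqrt{Q(\eta)}}.$$
Note that $|\xi_j|<\sqrt{-e_3}$. The principal value is the average of two contour integrals avoiding the pole, so $I$ and $J$ are real analytic in $\mc D$. Let
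$$\mc C:=\{(e_1,e_2,\xi_1)\in\mc D:\ I=2L,\ J=0\}.$$

\begin{proposition}\label{param}
Each point of $\mc C$ defines a solution of \eqref{strip} with minimal period $\omega$. Up to translation, every periodic solution which depends on $\theta$ is obtained in this way.
\end{proposition}

Let $\hat e:=\frac13(e_1+e_2+e_3)$, and let $\wp,\zeta,\sigma$ be the Weierstrass functions with $\wp'^2=4\prod_l(\wp-\hat e+e_l)$; see \cite[Chapters XX and XXIII]{ww}. Their lattice is generated by $\omega$ and $2iT$, where $T:=\int_0^\infty Q^{-1/2}$. The function
$$\mc E(t):=\hat e-\wp(it)$$
is even and $2T$-periodic, and it decreases from $+\infty$ to $e_3$ on $(0,T]$. For $t\in(0,2T)$,
\begin{equation}\label{txi}
t=\int_\xi^\infty Q^{-1/2}\quad\Longrightarrow\quad\mc E(t)=e_3+\xi^2.
\end{equation}

\begin{lemma}\label{lame}
If a periodic solution $w$ depends on $\theta$, then $q=\hat e+2\wp(z-z_0)$ for some $e_1<e_2<e_3$ and $z_0\in\C$.
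\end{lemma}

\begin{proof}
Let $P$ be the monic polynomial, of degree $1$ or $3$, whose roots are the endpoints of $\Sigma$. By Proposition \ref{onegap}, $\Theta^2-4=-Pn^2$ with $n$ entire, and $r:=R/n$ is entire in $E$. On the circles $\Pi|E|^{1/2}\in\pi(\mathbb N+\frac12)$, \eqref{asym} gives
$$r^2=\frac{PR^2}{4-\Theta^2}=\frac P{4E}(1+o(1)).$$
So $r=\pm\frac12$ in degree $1$, and $r=\pm\frac12(E-f(z))$ in degree $3$.

The matrix $\mathbf M(z)$ of $M$ on Cauchy data at $z$ has upper right entry $R$ and satisfies $\mathbf M'=[\mathbf A,\mathbf M]$, where $\mathbf A=\left(\begin{smallmatrix}0&1\\q-E&0\end{smallmatrix}\right)$. Expressing the other entries through $R$, the identity $\det\mathbf M=1$ becomes $R'^2-2RR''+4(q-E)R^2=\Theta^2-4$. Hence
$$r'^2-2rr''+4(q-E)r^2=-P(E).$$
In degree $1$ this makes $q$ constant, which Lemma \ref{basic}(c) excludes. In degree $3$, the coefficient of $E^2$ gives $q=3\hat e-2f$, and the choice $E=f(z)$ gives $f'^2=-4P(f)$. Since $f$ is not constant, $f=\hat e-\wp(z-z_0)$.
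\end{proof}

From now on we translate the variable so that
$$q(z)=\hat e+2\wp(z+iT).$$
This function is holomorphic for $|y|<T$ and real for $y=0$. Let $\sigma_3(z):=e^{-\zeta(iT)z}\sigma(z+iT)/\sigma(iT)$, which is even and real on $\R$. For $s\in\R\setminus2T\mathbb Z$, Hermite's function
$$\phi_s(z):=\frac{\sigma_3(z-is)}{\sigma_3(z)}e^{\zeta(is)z}$$
solves $H\phi_s=\mc E(s)\phi_s$ and satisfies $\ol{\phi_s(z)}=\phi_{-s}(\bar z)$. Therefore, on a line $y=\ell$,
\begin{equation}\label{modulus}
|\phi_s(z)|^2=\frac{\sigma(v-is)\,\sigma(v-2i\ell+is)}{\sigma(v)\,\sigma(v-2i\ell)}\,e^{2i\ell\zeta(is)},\qquad v=z+iT.
\end{equation}
The right-hand side is an elliptic function of $v$.

When $e_3<0$, we let $s$ be the zero of $\mc E$ in $(0,T)$ and set
$$\Phi(\ell):=2i\ell\zeta(is)+\frac12\log\left|\frac{\sigma(2i\ell-is)}{\sigma(2i\ell+is)}\right|.$$
This function is real and odd. The addition formula for $\zeta$ gives
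\begin{equation}\label{dphi}
\Phi'(\ell)=\frac{\mc E'(s)}{\mc E(2\ell)},\qquad\text{hence}\qquad\Phi(t/2)=\tfrac12\mc E'(s)K(\xi)
\end{equation}
for $t,\xi$ related as in \eqref{txi} with $\mc E(t)<0$.

\begin{lemma}\label{lines}
Let $|\ell|<T$.
\begin{itemize}
\item[(a)] Let $w>0$ satisfy $w\Delta w-|\nabla w|^2=1$ and $w_{zz}=qw$ in a closed strip containing the line $y=\ell$, with $w=c$ constant on this line. Then $\ell\ne0$, $\mc E(2\ell)=-1/(4c^2)$, and $w_y/(2w)=i\phi_{2\ell}'/\phi_{2\ell}$ on the line.
\item[(b)] If $\ell\ne0$ and $\mc E(2\ell)<0$, there is exactly one such function, namely
\begin{equation}\label{explicit}
w^\ell:=\frac{e^{-\Phi(\ell)}|\phi_s|^2+e^{\Phi(\ell)}|\phi_{-s}|^2}{2|W(\phi_s,\phi_{-s})|}.
\end{equation}
It is smooth for $|y|<T$ and has minimal period $\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On the line, $q=-1/(4c^2)-\gamma^2-i\gamma'$ with $\gamma=w_y/(2w)$. If $\ell=0$, then $q$ is real there, so $\gamma$ and $q$ are constant, which is false. If $\ell\ne0$, then $|\phi_{2\ell}|$ is a nonzero constant on the line by \eqref{modulus}. So $\tilde\gamma:=i\phi_{2\ell}'/\phi_{2\ell}$ is real and non-constant, and $q=\mc E(2\ell)-\tilde\gamma^2-i\tilde\gamma'$. Imaginary parts show that $\gamma-\tilde\gamma$ is a constant $d$. Real parts give $-1/(4c^2)-\mc E(2\ell)=2d\tilde\gamma+d^2$, so $d=0$.

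(b) The functions $\phi_{\pm s}$ have different zeros, so they are independent solutions of $\phi''=qw^0\phi/w^0=q\phi$, with constant Wronskian. Hence $w^\ell>0$, $w^\ell_{zz}=qw^\ell$ and $w^\ell w^\ell_{z\bar z}-|w^\ell_z|^2=\frac14$. By \eqref{modulus}, $w^\ell$ has period $\omega$, which is minimal because it is minimal for $q$.

On the line $y=\ell$, $w^\ell$ is an elliptic function of $v$ with at most simple poles at $0$ and $2i\ell$. The residues of $|\phi_{\pm s}|^2$ at $v=0$ are
$$\mp\sigma(is)\frac{\sigma(2i\ell\mp is)}{\sigma(2i\ell)}e^{\pm2i\ell\zeta(is)}.$$
Since $s<2|\ell|<2T-s$, the ratio $\sigma(2i\ell-is)/\sigma(2i\ell+is)$ is positive. So these residues cancel in \eqref{explicit}. An elliptic function with at most one simple pole is constant, hence $w^\ell$ is constant on the line. Uniqueness follows from (a) and Lemma \ref{basic}(b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{param}]
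Let $w$ be a periodic solution depending on $\theta$. The function $q$ of Lemma \ref{lame} has no poles in $\ol S$. So after our translation the strip is $\{y_0<y<y_1\}$, with $-T<y_0<y_1<T$. By Lemma \ref{lines}, $\mc E(2y_j)=E_j<0$ and $w=w^{y_0}=w^{y_1}$. Hence $\Phi(y_0)=\Phi(y_1)$. By \eqref{dphi}, $\Phi$ is strictly increasing on each of the intervals $\pm(\frac s2,T-\frac s2)$, so $y_0<0<y_1$.

Let $\xi_j$ correspond to $t_j:=2|y_j|$ through \eqref{txi}. Then $\xi_j^2=E_j-e_3$. The condition $y_1-y_0=L$ reads $I=2L$, and $\Phi(y_0)=\Phi(y_1)$ reads $J=0$.

It remains to check the signs. On $|\xi|<\sqrt{-e_3}$ the function $K$ is increasing, and $K(\xi)+K(-\xi)=2K(0)$. Moreover
\begin{equation}\label{kzero}
K(0)=\int_0^\infty\frac{Q(\eta)^{-1/2}-Q(\sqrt{-e_3})^{-1/2}}{\eta^2+e_3}\,d\eta<0,
\end{equation}
because $\pv\int_0^\infty(\eta^2+e_3)^{-1}d\eta=0$ and $Q$ increases on $(0,\infty)$. So $K(\xi_0)=-K(\xi_1)>K(-\xi_1)$, that is, $\xi_0+\xi_1>0$. As $|\xi_1|\le|\xi_0|$, also $\xi_0>0$. Thus $(e_1,e_2,\xi_1)\in\mc C$.

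Conversely, given a point of $\mc C$, define $t_j$ by \eqref{txi} and set $y_0=-t_0/2$, $y_1=t_1/2$. Then $y_1-y_0=L$ and $w^{y_0}=w^{y_1}$. By Lemma \ref{lines}, this function equals $w_j$ on the line $y=y_j$.
\end{proof}

\section{Finite-dimensional problem and conclusion}

Theorem \ref{periodic} follows from Proposition \ref{param} and the next statement.

\begin{proposition}\label{arc}
If $\max\varphi\le0$, then $\mc C$ is empty. If $\max\varphi>0$, then $\mc C$ is an open arc, which $\omega$ maps bijectively onto $(2\pi/k_*,+\infty)$.
\end{proposition}

Where $\xi_1>0$ we may use $(e_1,e_2,e_3)$ as coordinates, and
\begin{equation}\label{ij}
I=\sum_j\int_{E_j}^\infty\frac{dE}{2\sqrt{P(E)}},\qquad J=\sum_j\pv\int_{E_j}^\infty\frac{dE}{2E\sqrt{P(E)}}.
\end{equation}
These expressions are analytic for all $e_1,e_2,e_3<E_1$, in any order.

\begin{lemma}\label{mono}
The set $\mc C$ is a smooth curve. It can be oriented so that $\dot e_1<0$, $\dot e_2>0$, $\dot\xi_1>0$ and $\dot\omega<0$.
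\end{lemma}

\begin{proof}
Differentiating \eqref{ij} and using $\frac{e_l}{E(E-e_l)}=\frac1{E-e_l}-\frac1E$, we get
\begin{equation}\label{der}
e_l\,\pa_{e_l}J=\pa_{e_l}I-\tfrac12J,\qquad0<\pa_{e_1}I<\pa_{e_2}I<\pa_{e_3}I\quad\text{if }\xi_1>0.
\end{equation}
Denote derivatives in the coordinates $(e_1,e_2,\xi_1)$ by the subscripts $1,2,\xi$. Then
$$e_1J_1=I_1-\tfrac12J,\qquad e_2J_2=I_2-\tfrac12J,\qquad e_3J_\xi=I_\xi+\xi_1J.$$
By analyticity these identities hold in all of $\mc D$.

Clearly $I_1,I_2>0$ in $\mc D$. We claim that $I_\xi<0$. For $\xi_1>0$ this follows from \eqref{der}. For $\xi_1=0$ we have $I_\xi=-Q(0)^{-1/2}$. For $\xi_1<0$,
$$I=2\int_0^\infty\frac{d\xi}{\sqrt{Q(\xi)}}-\int_{E_1}^{E_0}\frac{dE}{2\sqrt{P(E)}}$$
has negative derivative in $e_3$, while $\pa e_3/\pa\xi_1>0$. This proves the claim.

On $\mc C$ we have $dJ=(I_1/e_1,I_2/e_2,I_\xi/e_3)$, which is independent of $dI$. So $\mc C$ is a smooth curve, with tangent vector
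\begin{equation}\label{tangent}
I_1\dot e_1=e_1(e_3-e_2),\qquad I_2\dot e_2=e_2(e_1-e_3),\qquad I_\xi\dot\xi_1=e_3(e_2-e_1).
\end{equation}
All the $e_l$ are negative, so $\dot e_1<0$, $\dot e_2>0$ and $\dot\xi_1>0$. If $\xi_1\le0$, then $\dot e_3\ge0$. If $\xi_1>0$, then by \eqref{der}
$$|\dot e_3|=\frac{|e_3|(e_2-e_1)}{\pa_{e_3}I}<\frac{|e_2|(e_3-e_1)}{\pa_{e_2}I}=\dot e_2.$$
In both cases $\dot e_2+\dot e_3>0$.

By \eqref{omega}, $\pa_{e_2}\omega<\pa_{e_3}\omega<0<\pa_{e_1}\omega$. The first inequality holds because $\pa_{e_3}\omega-\pa_{e_2}\omega$ is the integral over $(0,\frac\pi2)$ of $\cos2\vartheta$ times a decreasing function. Hence
$$\dot\omega=\dot e_1\,\pa_{e_1}\omega+\dot e_2\,(\pa_{e_2}\omega-\pa_{e_3}\omega)+(\dot e_2+\dot e_3)\,\pa_{e_3}\omega<0.\qedhere$$
\end{proof}

\begin{lemma}\label{closed}
The equations $I=2L$, $J=0$, written as in \eqref{ij}, have a solution $e^*$ with $e_1<e_2=e_3<E_1$ if and only if $\max\varphi>0$. It is unique, and it satisfies $e_1=-\kappa_*^2/4$ and $\omega=2\pi/k_*$. Near $e^*$, the set $\mc C$ is a single arc ending at $e^*$.
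\end{lemma}

\begin{proof}
Write $e_1=-\kappa^2/4$ and $e_2=e_3=e_1+k^2/4$ with $\kappa,k>0$. Then $\omega=2\pi/k$, and $e_3<E_1$ means $k<g_1(\kappa)$. The substitution $E=e_1+\eta^2/4$ gives
$$I=\frac2k\sum_j\artanh\frac k{g_j},\qquad J=\frac8{\kappa^2-k^2}\Big(\frac1\kappa\sum_j\artanh\frac{g_j}\kappa-\frac I2\Big).$$
Since $\artanh(g_j/\kappa)=\arcosh(\kappa w_j)$, the two equations are equivalent to \eqref{kstar} and $\varphi(\kappa)=0$. As noted in Section 2, they are solvable exactly when $\max\varphi>0$, and only by $(\kappa_*,k_*)$.

The identities in \eqref{der} also hold at $e^*$, so $dI$ and $dJ$ are independent there. By \eqref{tangent}, their common kernel is spanned by a vector with $\dot e_2>0>\dot e_3$. Thus the solution curve crosses the plane $e_2=e_3$ transversally, and exactly one half of it lies in $\mc D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{arc}]
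By Lemma \ref{mono}, each component of $\mc C$ is an open arc on which $e_1,e_2,\xi_1$ are monotone. A finite limit at either end lies on $\pa\mc D$. If such a limit has $e_1<e_2=e_3$, then it has $\xi_1>0$; otherwise $I\to+\infty$ by Fatou's lemma.

\emph{The forward end.} Here $e_2$ increases and $\xi_1^2<E_1-e_2$, so $e_2$ and $\xi_1$ converge. Suppose that $e_1\to-\infty$. We have
$$2L=I-e_3J=\sum_j\pv\int_{\xi_j}^\infty\frac{\xi^2\,d\xi}{(\xi^2+e_3)\sqrt{Q(\xi)}}.$$
The points $\xi_j$ stay away from $\pm\sqrt{-e_3}$, because $\xi_j^2+e_3=E_j$. Near the pole $\sqrt{-e_3}$, the factor $Q^{-1/2}$ tends to $0$ in $C^1$. Elsewhere the integrand is at most $|\xi|\,|\xi^2+e_3|^{-1}(\xi^2+e_3-e_1)^{-1/2}$ in modulus, and dominated convergence applies. So the right-hand side tends to $0$, which is absurd.

Hence there is a finite limit. By monotonicity it has $e_1<e_2$, and also $\xi_1>0$ if $E_0=E_1$. So it has $e_2=e_3$, and it is the point $e^*$. By Lemma \ref{closed}, $\mc C$ is empty if $\max\varphi\le0$, and has exactly one component otherwise. At its forward end $\omega\to2\pi/k_*$.

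\emph{The backward end.} Now $e_1$ increases and $e_2$ decreases, so there is a finite limit. Suppose it has $e_1<e_2$. If it has $e_2=e_3$, then $\xi_1>0$ on the whole arc. But then $e_3-e_2$ increases in the backward direction and cannot tend to $0$. The only other possibility is $E_0=E_1$ and $\xi_0=\xi_1=0$ in the limit, which gives $J\to2K(0)<0$ by \eqref{kzero}. Both are impossible. So the limit has $e_1=e_2$, and $\omega\to+\infty$ by \eqref{omega}.

Since $\omega$ is strictly monotone on $\mc C$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, items (i)--(iii)]
Item (i) follows from Lemma \ref{radial} and Lemma \ref{thresholds}. The latter also defines $\rho_k$ by $k_*(\rho_k)=k$ and gives its size. Under \eqref{subst}, solutions of order $k$ correspond to solutions of \eqref{strip} with minimal period $2\pi/k$. So (ii) follows from Theorem \ref{periodic}.

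By Lemma \ref{mono}, the Jacobian of $(I,J,\omega)$ does not vanish on $\mc C$. By the implicit function theorem and uniqueness, the point of $\mc C$ with $\omega=2\pi/k$ depends smoothly on $\rho$. So does the function \eqref{explicit}.

Let now $\rho\nearrow\rho_k$. By the transversality in Lemma \ref{closed}, the equations $I=2L$, $J=0$, $e_3-e_2=\varepsilon$ define a smooth map $e(\rho,\varepsilon)$ near $(\rho_k,0)$. For $\rho<\rho_k$ we have $\omega(e(\rho,0))<2\pi/k$. For a fixed small $\varepsilon>0$ and $\rho$ close to $\rho_k$ we have $\omega(e(\rho,\varepsilon))>2\pi/k$. So the parameters of $u_{k,\rho}$ tend to $e^*$.

The function $f=\hat e-\wp(z+iT)$ solves $f''=-2P'(f)$ with $f(0)=e_3$ and $f'(0)=0$. In the limit this initial datum is an equilibrium, so $q\to-\kappa_*^2/4$ locally uniformly in $\C$. The $y_j$ converge, and the $\gamma_j$ are bounded by \eqref{miura}. By Lemma \ref{basic}(b),(c), every subsequence of the $w$'s has a further subsequence converging to a solution independent of $\theta$ with $q=-\kappa_*^2/4$. By Lemma \ref{radial}, this is the radial solution with larger mass.
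\end{proof}

\section{Estimate of the mass}

It remains to prove item (iv) and the corollaries. From $\Delta\log w=w^{-2}$ we get
\begin{equation}\label{mass}
m(u)=2\int_0^L\!\!\int_0^{2\pi}w^{-2}\,d\theta\,dy=8\pi\big(\langle\gamma_1\rangle-\langle\gamma_0\rangle\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, item (iv)]
Let $d:=2\zeta(\omega/2)/\omega$. The function $\sigma_3'/\sigma_3-d\,z$ is holomorphic and $\omega$-periodic for $|y|<T$, so it has the same mean on all these lines. By Lemma \ref{lines}(a),
$$\langle\gamma_j\rangle=p(2y_j),\qquad p(t):=i\zeta(it)+d\,t.$$
The function $p$ is odd, and Legendre's relation gives $p(T)=\pi/\omega=k/2$. Moreover $p'=c-\mc E$, where $c:=\hat e+d$. This number is the mean of $\hat e-\wp(\theta+iT)$, so $e_2<c<e_3$. From \eqref{txi} and \eqref{mass},
$$\frac{m(u_{k,\rho})}{8\pi}=k+\int_{-\xi_1}^{\xi_0}\frac{\xi^2+e_3-c}{\sqrt{Q(\xi)}}\,d\xi.$$
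The integrand lies in $(0,1)$, and $\xi_0+\xi_1>0$. Since $\sqrt{|E_1|}=\rho/(2c_1)$, it suffices to prove that $\xi_0+\xi_1\le C\sqrt{|E_1|}$ with an absolute constant $C$.

If $\xi_1\le0$, then $\xi_0+\xi_1\le\sqrt{\xi_0^2-\xi_1^2}\le\sqrt{|E_1|}$.

If $\xi_1>0$, one of the two terms of $J$ in \eqref{ij}, say the one with index $j$, is nonpositive. For $|E|\le|e_3|/2$ we have
$$\sqrt{P(0)/P(E)}=\prod_l(1+E/|e_l|)^{-1/2}=1+O(|E|/|e_3|).$$
So either $|E_j|>|e_3|/2$, or
$$0\ge\pv\int_{E_j}^{|e_3|/2}\sqrt{\frac{P(0)}{P(E)}}\,\frac{dE}E\ge\log\frac{|e_3|}{2|E_j|}-C.$$
In both cases $|e_3|\le C|E_1|$. We conclude because $\xi_0,\xi_1<\sqrt{|e_3|}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{blow}]
The limit measure is not radial, so for large $n$ the solution $u_n$ is a rotation of some $u_{k_n,\rho_n}$. Since $m(u_n)\to8\pi N$, item (iv) gives $k_n=N$ for large $n$. The $N$ points therefore form a set invariant under the rotation by $2\pi/N$.
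\end{proof}

\begin{proof}[Proof of Corollary \ref{meanfield}]
Solutions of \eqref{mf} are the solutions of \eqref{liou} with mass $m$, for some $\rho>0$. The radial statement is in Lemma \ref{radial}. Set $\varepsilon_k:=\sup_{\rho<\rho_k}m(u_{k,\rho})-8\pi k$. By (iv), $0<\varepsilon_k\le C\rho_k$. The mass of $u_{k,\rho}$ is continuous in $\rho$, exceeds $8\pi k$, and tends to $8\pi k$ as $\rho\to0$. This gives the claim.
\end{proof}

\appendix
\section{Appendix: Radial computations}

The facts collected here are elementary and, for $V\equiv1$, essentially contained in \cite{lin,ns2}.

\begin{lemma}\label{radial}
Problem \eqref{strip} has two, one or no solutions independent of $\theta$, according as $\max\varphi$ is positive, zero or negative. Each of them is determined by its constant value of $q$. When there are two, the one with larger mass has $q=-\kappa_*^2/4$. If $w_j=c_j/\rho$ and $\rho$ is allowed to vary, each mass $m>0$ is attained by exactly one such solution.
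\end{lemma}

\begin{proof}
The solutions of $ww''-w'^2=1$ are $w=\kappa^{-1}\cosh(\kappa(y-y_*))$ with $\kappa>0$, and for them $q=-\kappa^2/4$. Since $w_0\ge w_1$, the boundary conditions force $y_*>0$, so $\kappa y_*=\arcosh(\kappa w_0)$. Thus $\kappa$ determines the solution.

Put $\eta:=\kappa(L-y_*)$ and $\eta_0(\eta):=\arcosh\big(\frac{w_0}{w_1}\cosh\eta\big)$. The boundary conditions become $\kappa=w_1^{-1}\cosh\eta$ and
$$\tilde\varphi(\eta):=\eta+\eta_0(\eta)-Lw_1^{-1}\cosh\eta=0.$$
For $\eta\ne0$ we have $|\eta_0'|=|\tanh\eta|/\tanh\eta_0\le1$, so $\tilde\varphi$ increases on $(-\infty,0]$. For $\eta\ge0$ it equals $\varphi(w_1^{-1}\cosh\eta)$. Hence $\tilde\varphi$ increases and then decreases, tends to $-\infty$ at both ends, and has maximum $\max\varphi$. This gives the count, and the larger zero corresponds to $\kappa_*$.

When $\rho$ varies, $w_0/w_1$ is fixed. Each $\eta$ with $\eta+\eta_0>0$ is then a zero of $\tilde\varphi$ for exactly one $\rho$. By \eqref{mass}, the corresponding mass is
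$$\frac{4\pi}L(\eta+\eta_0)(\tanh\eta+\tanh\eta_0).$$
As $|\eta_0'|\le1$ and $\eta_0\ge|\eta|$, both factors increase strictly on this range of $\eta$. Their product goes from $0$ to $+\infty$.
\end{proof}

\begin{lemma}\label{thresholds}
Let $w_j=c_j/\rho$ and
$$\rho^*:=\max_{t\ge1/c_1}\frac{\arcosh(c_0t)+\arcosh(c_1t)}{Lt}.$$
Then $\max\varphi$ has the sign of $\rho^*-\rho$. On $(0,\rho^*)$, the function $k_*(\rho)$ is continuous and decreases strictly from $+\infty$ to $0$. The numbers $\rho_k$ defined by $k_*(\rho_k)=k$ are comparable to $ke^{-kL/2}=k(a/b)^{k/2}$.
\end{lemma}

\begin{proof}
The first claim follows by setting $\kappa=\rho t$. At $\kappa_*$ we have $\pa_\rho\varphi<0$ and $\varphi'<0$. So $\kappa_*$ decreases with $\rho$, and hence so do $g_j(\kappa_*)$ and, by \eqref{kstar}, $k_*$. As $\rho\nearrow\rho^*$ we have $\varphi'(\kappa_*)\to0$, so $k_*\to0$.

As $\rho\to0$ we have $\kappa_*\to+\infty$ and $\kappa_*L=2\log(\kappa_*/\rho)+O(1)$. Also $\kappa_*-g_1\to0$, and $k_*\to+\infty$ by \eqref{kstar}. Since $g_0\ge g_1$, \eqref{kstar} gives $g_1\tanh(k_*L/2)\le k_*<g_1$. Therefore $\kappa_*-k_*\to0$, and $\rho$ is comparable to $k_*e^{-k_*L/2}$.
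\end{proof}

\end{document}
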